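# Hidden symmetries of Kähler manifolds and of manifolds with special holonomy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Killing tensor, of any degree, is parallel for every Kähler metric on a compact simply connected Calabi–Yau manifold or on a manifold of general type. The geodesic flow of such a metric is therefore never polynomially integrable. The same holds on compact quaternionic Kähler manifolds of negative scalar curvature. We also classify conformal Killing forms in the open cases of irreducible special holonomy in dimension at least five.

## 1. Introduction

### Killing tensors

A symmetric tensor $Q$, viewed as a homogeneous polynomial on each tangent space, is *Killing* if $(\nabla_vQ)(v)=0$ for all $v$. It is *conformal Killing* if $(\nabla_vQ)(v)$ is divisible by $g(v,v)$. Killing tensors are the first integrals of the geodesic flow that are homogeneous polynomials in the momenta. Deciding which closed manifolds have integrable geodesic flows is a classical problem [BJ].

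The main known obstructions are these.

- Bochner showed that Killing vector fields on a compact manifold with $\mathrm{Ric}\le0$ are parallel. In higher degree this is known for nonpositive *sectional* curvature [DS, HMS].
- Kolokoltsov [Ko], following Kozlov, showed that closed surfaces of genus at least two have no nontrivial polynomial integrals.
- Taimanov [Ta] obstructed analytic integrability through the fundamental group. Paternain [Pa] obtained obstructions for simply connected manifolds under additional hypotheses on the integrals.
- A generic metric has no nontrivial polynomial integrals [KM].

These results do not decide whether a Calabi–Yau metric can have a polynomial integral independent of the energy. To my knowledge this was open even for quadratic integrals on K3 surfaces. We settle it in all degrees and dimensions, and without the Einstein equation.

**Theorem A.** *Let $M$ be a compact Kähler manifold of complex dimension at least two. Assume one of the following:*

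*(a) $M$ is of general type;*

*(b) $c_1(M)_{\mathbb R}=0$ and $\pi_1(M)$ is finite;*

*(c) $M$ is a simply connected surface that is not rational.*

*Then, for every Kähler metric on $M$, all Killing tensors and all trace-free conformal Killing tensors are parallel.*

**Theorem B.** *The same conclusion holds for compact Ricci-flat Kähler manifolds of complex dimension at least two, and for compact quaternionic Kähler manifolds of negative scalar curvature.*

**Corollary C.** *Let $g$ be a metric as in Theorem A, or a non-flat metric as in Theorem B, and let $\tilde g$ be conformal to $g$. The geodesic flow of $\tilde g$ is not Liouville integrable by polynomial integrals. If the holonomy group of $g$ is transitive on the unit sphere, every polynomial integral is a polynomial in the energy.*

By the de Rham and Berger–Simons theorems, the last sentence covers every Kähler metric on a K3 surface or on a smooth hypersurface of degree at least $r+1$ in $\mathbb{CP}^r$, $r\ge3$. We do not treat arbitrary Riemannian metrics on these manifolds, or Killing tensors for holonomy $G_2$ and $\mathrm{Spin}(7)$.

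### Conformal Killing forms

A $p$-form $u$ on an $m$-manifold is *conformal Killing* if
$$\nabla_Vu=V\lrcorner a+V\wedge b,\qquad a=\frac{du}{p+1},\quad b=-\frac{\delta u}{m-p+1}.\tag{1}$$
It is a *Killing form* if $b=0$. The Hodge star preserves (1).

In the compact case, solutions are classified on Kähler manifolds with $m\ge6$ [MS1, NS] and on products [MS3]. For the other special holonomies only partial results were known.

- On compact quaternionic Kähler manifolds, Killing forms of degree at least two are parallel [MS2]. Conformal Killing 2-forms are parallel except on $\mathbb{HP}^n$ [DP].
- On compact simply connected irreducible symmetric spaces, Killing forms of degree at least two are parallel except on spheres [BMS]. Conformal Killing 2-forms are parallel except on spheres, $\mathbb{CP}^n$ and $\mathbb{HP}^n$ [MS4]. That 2026 paper explicitly leaves $p\ge3$ open.
- For compact $G_2$ and $\mathrm{Spin}(7)$ manifolds, [Se] leaves open the degrees $3,4$ and $3,4,5$ respectively.

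**Theorem D.** *A conformal Killing $p$-form is parallel in each of the following cases:*

1. *$M$ is compact, $\mathrm{Ric}=\lambda g$ with constant $\lambda\le0$, and $1\le p\le m-1$.*
2. *$M$ is locally isometric to an irreducible symmetric space of rank at least two and $2\le p\le m-2$, or to the Cayley plane and $3\le p\le13$.*
3. *$M$ is compact quaternionic Kähler and $3\le p\le m-3$.*

**Corollary E.** *Let $M$ be compact with irreducible restricted holonomy other than $SO(m)$ and $U(m/2)$. Every conformal Killing $p$-form with $2\le p\le m-2$ is parallel, unless the universal cover is $\mathbb{HP}^n$ and $p\in\{2,m-2\}$.*

Indeed, by Berger's theorem $M$ is Einstein, and is Ricci-flat, quaternionic Kähler or locally symmetric. If $\lambda\le0$, use D(1). Otherwise apply D(2), D(3) and the quoted results on 2-forms to the compact universal cover.

### Method

The starting point is the idea of Moriyama and Nitta [MN]. They encode a multivector field by its extreme component with respect to a varying complex structure, which turns a first-order equation into a Cauchy–Riemann equation. That component need not be holomorphic, but its derivative supplies a holomorphic object.

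For Killing tensors we iterate this step and show that it terminates. On a Riemann surface the extreme component is the holomorphic differential of Birkhoff and Kolokoltsov. A related one-step prolongation for forms appears in [NS]. For conformal Killing forms we lift to isotropic planes and use the brackets of the resulting equations.

## 2. Conventions

Manifolds are smooth and connected, and $m=\dim_{\mathbb R}M$. Let $T=\mathbb C^m$ be the complexified model tangent space, identified with its dual by the bilinear form $g$.

Let $\mathcal F$ be a bundle of orthonormal frames preserved by the Levi-Civita connection. Tensor fields are equivariant functions on $\mathcal F$. The horizontal vector field $B(V)$, $V\in T$, acts on them as $\nabla_V$. These fields are divergence-free. With $A^*$ denoting a fundamental vertical field,
$$[B(V),B(W)]=-R(V,W)^*,\qquad [A^*,B(V)]=B(AV).\tag{2}$$

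For a quaternionic Kähler manifold, $m=4n\ge8$ and the structure group is $Sp(n)Sp(1)$. We have $T=E\otimes H$, $g=\omega_E\otimes\omega_H$ and $\mathrm{Ric}=\lambda g$. Write $eh=e\otimes h$, and let $h,\bar h$ be a unitary basis of $H$. Then $Eh$ and $E\bar h$ are the spaces $T^{0,1}$ and $T^{1,0}$ of a complex structure $I$ in the twistor sphere. Put $N_h=\omega_H(h,\cdot)h\in\mathfrak{sl}(H)$.

The curvature is a multiple of that of $\mathbb{HP}^n$ plus a tensor in $S^4E$ [Sa]. Consequently, for a constant $c\ne0$ and a real orthonormal basis $v_i$,
$$R(eh,e'h)=c\lambda\,\omega_E(e,e')N_h,\qquad \sum_iR(v_i,Iv_i)=-\frac{2n\lambda}{n+2}\,I.\tag{3}$$

## 3. Killing tensors

Let $M$ be Kähler with $m\ge4$, using unitary frames, or quaternionic Kähler. Write $v=x+y$ with $x\in T^{0,1}$ and $y\in T^{1,0}$.

Let $Q\neq0$ be a trace-free conformal Killing tensor. Decompose $Q=\sum Q_{r,s}$ by degree in $x$ and $y$. Choose $r$ maximal with $Q_{r,s}\not\equiv0$ on $\mathcal F$.

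**Proposition 1.** *For some $d$, we have $B(x_1)\cdots B(x_d)Q_{r,s}=0$ for all $x_i\in T^{0,1}$.*

*Proof.* First, these derivatives are symmetric in the $x_i$. In the Kähler case the $B(x_i)$ commute, since the curvature has type $(1,1)$. In the quaternionic case,
$$N_h^*Q_{r,s}=-N_h\cdot Q_{r+1,s-1}=0.$$
By (2) and (3), $N_h^*$ commutes with each $B(x_i)$, and $[B(x_i),B(x_j)]$ is a constant multiple of $N_h^*$. Symmetry follows.

The part of $(\nabla_vQ)(v)$ of bidegree $(r+1,s)$ is $(B(x)Q_{r,s})(v)$. Since $g(v,v)=2g(x,y)$ is bihomogeneous,
$$(B(x)Q_{r,s})(x+y)=0\quad\text{whenever }x+y\text{ is null}.\tag{4}$$

Let $S$ be the space of trace-free polynomials of bidegree $(r,s)$, and let $d=\dim S$. The null cone is irreducible, and restriction to it is injective on $S$. Hence, for a dense set of $d$-tuples of null vectors $x_i+y_i$, evaluation at the tuple is injective on $S$.

By symmetry and (4), the polynomial $B(x_1)\cdots B(x_d)Q_{r,s}\in S$ vanishes at every $x_i+y_i$. It is therefore zero for a dense set of tuples, and so for all of them. ∎

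Let $j\ge0$ be maximal such that
$$\phi=\big(B(x_1)\cdots B(x_j)Q_{r,s}\big)_{x_1,\dots,x_j}$$
is not identically zero, and put $w=r+j-s$. Then $B(x)\phi=0$ for all $x\in T^{0,1}$.

In the Kähler case, $g$ identifies $(T^{0,1})^*$ with the holomorphic tangent bundle $\Theta$, and $\nabla^{0,1}$ with $\bar\partial$. Thus
$$0\ne\phi\in H^0\big(M,\ \Theta^{\otimes(r+j)}\otimes(\Theta^*)^{\otimes s}\big).\tag{5}$$

We may take $Q$ real. Then $\overline{Q_{r,s}}=Q_{s,r}$, so $r\ge s$ and $w\ge0$. **If $w=0$, then $Q$ is parallel.** Indeed, in that case $j=0$ and $Q=Q_{r,r}$, so $\nabla^{0,1}Q=0$. Conjugation gives $\nabla Q=0$.

We now prove Theorems A and B for trace-free conformal Killing tensors.

### Case A(a)

The manifold is projective. By [BCHM] it has a canonical model $Y$, with canonical singularities and $K_Y$ ample. Outside a subset of codimension two, $Y$ is isomorphic to an open subset of $M$.

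The tangent sheaf of such a variety is $K_Y$-semistable [Gu], and so are its reflexive tensor constructions. By (5), $\phi$ gives a nonzero section of one of these, of slope $-wK_Y^{\dim Y}/\dim Y$. A semistable sheaf of negative slope has no nonzero section. Hence $w=0$.

### Case A(b) and Ricci-flat Kähler metrics

Suppose $c_1(M)_{\mathbb R}=0$. Yau's theorem provides a Ricci-flat Kähler metric $g_0$, and by Bochner's principle $\phi$ is $g_0$-parallel [Bea]. Its $g_0$-Hermitian dual $\phi^\vee$ is then holomorphic, and the contraction $\phi^\vee(\phi)$ is a positive constant.

Suppose $j\ge1$. Then $\phi^{i\cdots}=g^{i\bar l}\nabla_{\bar l}\psi^{\cdots}$, where $\psi$ is the preceding derivative. Contracting $\phi^\vee$ with $\psi$ gives a $(1,0)$-form $\beta$ with
$$g^{i\bar l}\nabla_{\bar l}\beta_i=\phi^\vee(\phi)>0.$$
The left side is a $g$-divergence, so this is impossible. Thus $j=0$, and $Q_{r,s}$ is a $g_0$-parallel section of $S^r\Theta\otimes S^s\Theta^*$.

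If $g$ is Ricci-flat, take $g_0=g$, subtract $Q_{r,s}$ from $Q$, and repeat. The argument for $j=0$ did not use reality, so this proves that $Q$ is parallel.

In case A(b), pass to the universal cover. The holonomy group of $g_0$ is a product of groups $SU(k)$, $k\ge2$, and $Sp(k)$ [Bea]. Each is transitive on the unit sphere of its factor. Using $g_0$, regard $\phi$ as a holonomy-invariant polynomial of bidegree $(r,s)$ on the real tangent space. It is invariant under multiplication by $e^{it}$, so $r=s$ and $w=0$.

### Case A(c)

By the classification of surfaces and the previous cases, we may assume that $M$ is a non-minimal blow-up of a K3 surface or has Kodaira dimension $\kappa(M)=1$. Negative powers of $K_M$ then have no nonzero sections.

Suppose $w>0$. A component of $\phi$ is a nonzero section of $S^l\Theta^*\otimes K_M^{-t}$ with $2t-l=w$. Thus $l>0$. All homogeneous $SL_2$-invariants of positive degree of this binary form vanish, since they are sections of negative powers of $K_M$.

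By Hilbert's criterion, the form has at a general point a linear factor of multiplicity $\mu>l/2$. This factor defines a saturated invertible subsheaf $L\subset\Theta^*$. The leading coefficient is a nonzero section of
$$L^{\mu}\otimes(K_M\otimes L^{-1})^{l-\mu}\otimes K_M^{-t}=L^{2\mu-l}\otimes K_M^{-(t+\mu-l)}.$$
Both $2\mu-l$ and $t+\mu-l$ are positive, so $\kappa(L)\ge\kappa(M)$.

A K3 surface has no symmetric differentials, by Bochner's principle, and neither do its blow-ups. So $\kappa(M)=1$. But a simply connected Kähler surface with $\kappa\le1$ is special in Campana's sense, and therefore has no invertible $L\subset\Theta^*$ with $\kappa(L)\ge1$ [Ca, §§2–3]. Hence $w=0$.

### Negative quaternionic Kähler metrics

Let $x_i$ be a unitary basis of $T^{0,1}$. By (2) and (3),
$$\sum_i[B(x_i),B(\bar x_i)]\phi=-\frac{n\lambda}{n+2}\,w\phi.$$
Pair with $\phi$, integrate over $\mathcal F$, and use $B(x_i)\phi=0$. This gives
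$$\sum_i\|B(\bar x_i)\phi\|^2=\frac{n\lambda}{n+2}\,w\,\|\phi\|^2.$$
Since $\lambda<0$ and $w\ge0$, we get $w=0$.

### Killing tensors and Corollary C

Regard tensors as polynomials on $T^*M$. Let $\mathcal K_k$ be the space of degree $k$ integrals of $\tilde g$. Let $\mathcal P_k$ be the space of $g$-parallel symmetric $k$-tensors, and $\mathcal P_k^0$ its trace-free part.

The trace-free part of an element of $\mathcal K_k$ is conformal Killing for $g$, so it lies in $\mathcal P_k^0$. If it vanishes, the element is the energy times an element of $\mathcal K_{k-2}$. By induction,
$$\dim\mathcal K_k\le\dim\mathcal P_k^0+\dim\mathcal P_{k-2}=\dim\mathcal P_k.$$
For $\tilde g=g$ this gives $\mathcal K_k=\mathcal P_k$, completing Theorems A and B. It also proves the last assertion of Corollary C.

The metrics in Theorem A are not flat, since a compact flat Kähler manifold is finitely covered by a torus. For non-flat $g$, generic holonomy orbits have positive dimension, so $\sum_{k\le l}\dim\mathcal P_k=O(l^{m-1})$. But $m$ independent polynomial integrals would force growth of order $l^m$. ∎

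## 4. Forms on Einstein manifolds: proof of D(1)

On $k$-forms write $\Delta=\nabla^*\nabla+k\lambda+\mathcal R$. Here $\mathcal R\psi$ is a fixed multiple of $\sum R(v_i,v_j)\wedge v_i\lrcorner v_j\lrcorner\psi$. For a solution of (1), the two Bianchi identities give
$$d(\mathcal Ru)=(p-1)\mathcal Ra$$
[NS, Proposition 2.1(ii)].

Equation (1) gives $\nabla^*\nabla u=\delta a-db$ and $\Delta u=(p+1)\delta a-(m-p+1)db$. Therefore
$$p\,\delta a-(m-p)\,db=p\lambda u+\mathcal Ru.$$
Applying $d$ yields $p\Delta a=p(p+1)\lambda a+(p-1)\mathcal Ra$. Eliminating $\mathcal Ra$ gives the first identity below, and the local Hodge star gives the second:
$$\begin{aligned}\Delta a+(p-1)\nabla^*\nabla a&=(p+1)\lambda a,\\ \Delta b+(m-p-1)\nabla^*\nabla b&=(m-p+1)\lambda b.\end{aligned}\tag{6}$$

If $M$ is compact and $\lambda\le0$, integration shows that $a$ and $b$ are harmonic. They are respectively exact and coexact, so they vanish. ∎

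## 5. The lift to isotropic planes: proof of D(2)

From now on $u$ is real and, by Hodge duality, $p\le m/2$. For a $p$-plane $P\subset T$ with basis $Z_1,\dots,Z_p$, define the function $f_P=u(Z_1,\dots,Z_p)$ on $\mathcal F$. Equation (1) gives
$$B(V)f_P=a(V,P)+(V\wedge b)(P).\tag{7}$$
If $P$ is isotropic, this vanishes for $V\in P$. Hence **the Lie algebra generated by $B(P)$ annihilates $f_P$.** If $b=0$, this holds for every $P$.

We also use the standard fact that isotropic decomposable $k$-vectors span $\Lambda^k\mathbb C^l$ when $k\le l/2$.

On a locally symmetric space, take $\mathcal F$ to be a local holonomy bundle. The fields in (2) span the complex symmetric Lie algebra $\mathfrak g=\mathfrak k\oplus T$. Let $\sigma$ be its involution.

### Rank at least two

Let $\mathfrak a\subset T$ be the complexified tangent space of a maximal flat, with root spaces $\mathfrak g_\alpha$. Then
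$$T=\mathfrak a\oplus\bigoplus_{\alpha>0}T_\alpha,\qquad T_\alpha=(1-\sigma)\mathfrak g_\alpha.$$
Call $X\in\mathfrak a$ *generic* if the numbers $\alpha(X)$ are distinct and nonzero. The algebra generated by such an $X$ and a vector $Z\in T$ contains all root components $Z_\alpha$.

The bracket $[Z_\alpha,Z_{-\alpha}]$ is a nonzero multiple of the coroot whenever the $T_\alpha$-component of $Z$ is non-null. If this holds for all $\alpha$, the generated algebra contains $\mathfrak a$.

*Step 1: $b=0$.* Choose real orthonormal $A_1,A_2\in\mathfrak a$ with $A_1$ generic, and let $\Pi$ be their span. The vectors $X=A_1+iA_2$ and $\bar X$ are generic and null. Take $P=\mathbb CX\oplus P'$ with $P'\subset\Pi^\perp$ isotropic of dimension $p-1$.

Each $T_\alpha$ is a proper nondegenerate subspace of $\Pi^\perp$, and $\dim\Pi^\perp\ge3$. So a general null vector of $\Pi^\perp$ has all its $T_\alpha$-components non-null. Hence $B(\bar X)f_P=0$ for general $P'$, and by continuity for all $P'$. By (7),
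$$a(\bar X,X,P')+2b(P')=0.$$
Exchanging $X$ and $\bar X$ shows that $b(P')=0$. Thus $b|_{\Pi^\perp}=0$, and in every frame
$$|b|^2\le|A_1\lrcorner b|^2+|A_2\lrcorner b|^2.$$
Averaging over the irreducible holonomy group gives $|b|^2\le\frac{2(p-1)}m|b|^2$. So $b=0$.

*Step 2: $a=0$.* Fix a generic $A\in\mathfrak a$ and arbitrary $Z_3,\dots,Z_p$. Put $\beta(V,Z)=a(V,A,Z,Z_3,\dots,Z_p)$. Since isotropy is no longer required, $\beta(V,Z)=0$ whenever $V\in T$ lies in the algebra generated by $A$ and $Z$.

Taking $Z$ general gives $\beta(\mathfrak a,T)=0$. Taking $Z=V+Z'$ shows that distinct summands $T_\alpha$ are $\beta$-orthogonal. It remains to show that $\beta(T_\alpha,T_\alpha)=0$.

Put $\mathfrak n=\sum_{\gamma\notin\mathbb R\alpha}\mathfrak g_\gamma$. Then $\mathfrak n+[\mathfrak n,\mathfrak n]$ is a nonzero $\sigma$-stable ideal, so it equals $\mathfrak g$. Hence $T_\alpha$ is spanned by vectors
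$$V=(1-\sigma)[x,y],\qquad x\in\mathfrak g_\gamma,\quad y\in\mathfrak g_{\alpha-\gamma},\quad\gamma\notin\mathbb R\alpha.$$
Put $Z''=(1-\sigma)(x+y)$. For every $Z'\in T_\alpha$, including zero, $V$ lies in the algebra generated by $A$ and $Z'+Z''$. Subtracting the two resulting identities gives $\beta(V,Z')=0$.

So $A\lrcorner a=0$ in every frame, and $a=0$ by irreducibility.

### The Cayley plane

Use the standard $\mathbb Z_3$-grading
$$\mathfrak f_4=\mathfrak{sl}(U)\oplus\mathfrak{sl}(U')\oplus(S^2U\otimes U')\oplus(S^2U^*\otimes U'^*),$$
where $U$ and $U'$ have bases $e_0,e_1,e_2$ and $f_1,f_2,f_3$. The involution defined by $\mathrm{diag}(1,-1,-1)\in SL(U)$ has a 16-dimensional $(-1)$-eigenspace, so we may take it as $\sigma$. With $E_{ij}$ the matrix units of $\mathfrak{gl}(U)$, the vectors
$$X=E_{01}+E_{20},\qquad Y=E_{02}-E_{10},$$
$$Z=e_0e_1\otimes f_1+e_0e_2\otimes f_2+e^0e^1\otimes f^1-e^0e^2\otimes f^2$$
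span an isotropic 3-plane in $T$.

Since $[X,Y]=\mathrm{diag}(-2,1,1)$, the vectors $X,Y$ generate $\mathfrak{sl}(U)$. The $\mathfrak{sl}(U)$-module generated by $Z$ contains $S^2U\otimes f_i$ and $S^2U^*\otimes f^i$ for $i=1,2$. Their brackets give the same spaces for $i=3$. So $X,Y,Z$ generate $\mathfrak f_4$.

Generation is a Zariski-open condition. For $3\le p\le8$, each component of the variety of isotropic $p$-planes contains a plane through $X,Y,Z$. Hence $(\nabla_Vu)(P)=0$ for general isotropic $P$, and $\nabla u=0$. ∎

## 6. Quaternionic Kähler manifolds: proof of D(3)

By D(1) we may assume $\lambda>0$ and $3\le p\le2n$. By the theorem of [MS2] quoted above, it suffices to prove $b=0$.

In this section "invariant" means $Sp(1)$-invariant, and "spin $\frac12$" means isotypic of type $H$. Let $E_\nu$ be the irreducible $Sp(n)$-module of highest weight $\nu$. Put $\mathfrak h=\mathfrak{sp}(n)\oplus\mathfrak{sp}(1)\subset\Lambda^2T$, so that $\mathfrak h^\perp=E_{11}\otimes S^2H$.

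Let $\omega_\alpha$ be the Kähler forms of $I_1,I_2,I_3$, and let $\Omega=\sum\omega_\alpha\wedge\omega_\alpha$. The map $\beta\mapsto\beta\lrcorner\Omega$ has eigenvalues $-6$, $2$, $4n+2$ on $\mathfrak{sp}(n)$, $\mathfrak h^\perp$, $\mathfrak{sp}(1)$. Equivariant maps between form bundles commute with $\nabla^*\nabla$ and $\Delta$.

For a quaternionic line $T_i=L_i\otimes H$, put $\Lambda_i^+=\Lambda^2L_i\otimes S^2H$. This space is spanned by the restrictions $\omega_\alpha^{(i)}$. Let $\pi_i$ be the orthogonal projection of $\Lambda T$ onto $\Lambda_i^+\otimes\Lambda T_i^\perp$. It commutes with $Sp(1)$ and with the Hodge star.

**Lemma 2.** *Suppose a $k$-form is killed by $\pi_1$ for every quaternionic line $T_1$. If $n=2$ and $k\in\{3,5\}$, or if $n\ge3$ and $3\le k\le4n-3$, then it is zero.*

*Proof.* Such forms make up a submodule $\mathcal U$. First let $n=2$. Then
$$\Lambda^3T=(E\otimes S^3H)\oplus(T\lrcorner\Omega)\oplus(E_{21}\otimes H).$$
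The image of $\pi_1$ is $L_2\otimes(S^3H\oplus H)$, where $T_2=T_1^\perp$. It meets the first summand and is not orthogonal to the second. Its spin $\frac12$ part is not contained in the second, because a nonzero $V\lrcorner\Omega$ has a component in $\Lambda^3T_1\oplus\Lambda^3T_2$. So $\pi_1$ kills no summand. Hence $\mathcal U$ vanishes in degree 3, and dually in degree 5.

Also, $\mathcal U$ contains no nonzero $Sp(2)$-fixed form of degree 2, 4 or 6. In degrees 2 and 4 such forms are linear or quadratic in the $\omega_\alpha$, and $\pi_1$ is injective on these. Degree 6 is dual to degree 2.

Now let $n\ge3$, and split $T$ into orthogonal lines. Consider the multidegrees $(d_1,\dots,d_n)$ occurring in elements of $\mathcal U$. By the case $n=2$, no sum $d_i+d_j$ equals 3 or 5.

If $d_1+d_2\in\{2,4,6\}$, then both parities of $d_1$ occur with that sum and the same $d_3,\dots,d_n$. Otherwise $\mathrm{diag}(-1,1)$ would act as a scalar on the $Sp(2)$-module of coefficient forms on $T_1\oplus T_2$. Since $Sp(2)/\pm1$ is simple, that module would be trivial, which we have excluded.

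If $d_1+d_2=4$, the odd pair $\{1,3\}$ forces $d_3$ to be odd. An even pair, $\{0,4\}$ or $\{2,2\}$, forces it to be even. So no pair has sum 4.

If $d_1+d_2=2$, the pairs $\{1,1\}$ and $\{0,2\}$ force all other $d_i$ to vanish, so $k=2$. Dually, a pair with sum 6 gives $k=4n-2$. Otherwise all pair sums lie in $\{0,1,7,8\}$, and $k\le1$ or $k\ge4n-1$. ∎

By (3) and Section 5, $N_h^*f_P=0$ whenever the isotropic plane $P$ contains $L_1h$.

For $p\ge4$, take orthogonal lines $T_1,T_2$ with complement $T''$. Let $P=L_1h\oplus L_2h'\oplus P''$, with $h,h'$ independent and $P''\subset T''$ isotropic. The elements $N_h,N_{h'}$ generate $\mathfrak{sl}(H)$, and these $p$-vectors span the image of $\pi_1\pi_2$. Hence
$$\pi_1\pi_2(A\cdot u)=0\quad\text{for all }A\in\mathfrak{sl}(H).\tag{8}$$

### Degrees $5\le p<2n$

Apply Lemma 2 to (8), first on $T_1^\perp$ and then on $T$. It follows that $u$ is invariant. So either $u=0$, or $p=2k$ and each $\nabla_Vu$ has type $(k,k)$.

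Let $\theta$ be the component of $\nabla u$ in $Eh\otimes\Lambda^pT$. It is a weight component for $Sp(1)$, so it again has the form $\theta_V=V\lrcorner a'+V\wedge b'$. Moreover $N_h\cdot a'=0$, and $\theta_V=0$ for $V\in Eh$.

The 2-form corresponding to $N_h$ is a nondegenerate element $\varpi=\sum x_i\wedge x_i'\in\Lambda^2(Eh)$. Therefore
$$0=\sum_i\big(x_i\wedge\theta_{x_i'}-x_i'\wedge\theta_{x_i}\big)=\pm N_h\cdot a'+2\varpi\wedge b'=2\varpi\wedge b'.$$
The form $b'$ has degree $k<n$ in $Eh$, so $b'=0$ by the linear Lefschetz theorem. The same applies to $\bar h$. Hence $b=0$.

### Degree 3

Take $P=L_1h\oplus\mathbb C\,e\bar h$ with $e\perp L_1$. Then $N_h^*f_P=0$ gives $u(L_1h,eh)=0$. The 3-vectors $\Lambda^2L_1\wedge e$ span $\Lambda^3E$. So $u$, and hence every $V\lrcorner a+V\wedge b$, vanishes on $Eh$ for all $h$.

Taking $V\in Eh$ gives $a|_{Eh}=0$. Differentiating in $h$ shows that the alternation of $a(e_0\bar h,e_1h,e_2h,e_3h)$ in the $e_i$ vanishes. Taking $V=e_0\bar h$ and alternating now gives
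$$\omega_E\wedge b|_{Eh}=0.$$
For $n\ge3$, this means $b\in\mathfrak{sp}(n)$.

For $n=2$, it allows an additional component $b_1\in\mathfrak h^\perp$. The equations with $V=e_0\bar h$ determine $b|_{Eh}$ from $a$, so $b_1$ is an equivariant image of $a$. It therefore satisfies both equations (6), which give $\nabla^*\nabla b_1=\lambda b_1$ and $\Delta b_1=2\lambda b_1$. But $\mathcal R$ vanishes on $\mathfrak h^\perp$, so $\Delta b_1=\nabla^*\nabla b_1+2\lambda b_1$. Hence $b_1=0$.

Define the 1-form $\xi(V)=\langle u,V\lrcorner\Omega\rangle$. The action of $b\in\mathfrak{sp}(n)$ annihilates $\Omega$, so (1) gives
$$\langle d\xi,b\rangle=\pm\langle a,b\cdot\Omega\rangle-2\langle b\wedge b,\Omega\rangle=12|b|^2.$$
Since $\delta b=0$, integration gives $b=0$.

### Degree $2n$

For an $Sp(n)Sp(1)$-stable subspace $\mathfrak s\subset\Lambda^2T$ with real orthonormal basis $A_i$, put $C_{\mathfrak s}=\sum A_i\otimes A_i$, acting on $T\otimes\Lambda^pT$ (compare [Se, §3]). The curvature vanishes on $\mathfrak h^\perp$, so integration by parts gives $\int\langle C_{\mathfrak h^\perp}\nabla u,\nabla u\rangle=0$.

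The operator $C_{\Lambda^2T}$ equals $p$ and $m-p$ on the two terms of (1). Hence
$$\int\langle C_{\mathfrak h}\nabla u,\nabla u\rangle=2n\int|\nabla u|^2.\tag{9}$$

The Casimir of $\mathfrak h$ on $E_\nu\otimes S^kH$ is $\frac12\sum\nu_i(\nu_i+2n+2-2i)+\frac{k(k+2)}{2n}$. So the eigenvalues of $C_{\mathfrak h}$ on $T\otimes E_\nu\otimes S^kH$ are $\varepsilon+\eta$, where:

- $\varepsilon=\frac12(i-1-\nu_i)$ if $\nu_i$ is raised, and $\varepsilon=\frac12(\nu_i+2n+1-i)$ if it is lowered;
- $\eta=-\frac k{2n}$ if $k$ is raised, and $\eta=\frac{k+2}{2n}$ if it is lowered.

In forms, $\nu_i\le2$ and $k\le2n$. So $C_{\mathfrak h}\le n+2+\frac1n$, and (9) gives $\nabla u=0$ for $n\ge3$.

For $n=2$, the summands of $\Lambda^4T$ are
$$\mathbb C,\quad S^4H,\quad E_{22},\quad E_{11},\quad E_{11}\otimes S^2H,\quad S^2E\otimes S^2H.$$
The corresponding largest eigenvalues are $0,\frac32,\frac52,2,3,4$. The value 4 occurs only on one copy of $E\otimes H$. By (9), $\nabla u$ lies in that copy.

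### Degree 4

Identify $\nabla u$ with the pair $(a,b)$. We claim that it lies in a module $F\subset\Lambda^5T\oplus\Lambda^3T$ satisfying
$$F\hookrightarrow(E\oplus E_{111}\oplus E_{221})\otimes H.\tag{10}$$
For $n=2$ we have just shown this, with only the first summand.

For $n\ge3$, let $F$ consist of the pairs for which every $\pi_1\pi_2(V\lrcorner a+V\wedge b)$ is invariant. It contains $\nabla u$ by (8).

The projection $F\to\Lambda^5T$ is injective. Indeed, suppose $a=0$ and take $V=eh''\in T_1$. Up to a nonzero constant,
$$(V\wedge b)(L_1h,L_2h')=\omega_H(h'',h)\,b(eh,L_2h').$$
Invariance makes this a constant multiple of $\omega_H(h,h')^2$, so it is zero. Thus $\pi_2b=0$ for all $T_2$, and $b=0$ by Lemma 2.

Taking $V\in T''$ gives
$$\pi_1\pi_2a\in T''\otimes(\Lambda_1^+\otimes\Lambda_2^+)^{Sp(1)}.\tag{11}$$
By Lemma 2, applied twice, $a$ has spin $\frac12$. By Littlewood's restriction rule, the spin $\frac12$ parts of $\Lambda^3T$ and $\Lambda^5T$ are
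$$(E\oplus E_{21})\otimes H\qquad\text{and}\qquad(E\oplus E_{21}\oplus E_{111}\oplus E_{221})\otimes H.$$

To exclude $E_{21}$, consider the equivariant map $\mu(\psi)=\sum\omega_\alpha\wedge(I_\alpha\cdot\psi)$ between these two spaces. It sends $E\otimes H$ into $T\wedge\Omega$, whose elements satisfy (11). For $0\ne v\in T''$, the form $\psi=\sum\omega_\gamma^{(1)}\wedge I_\gamma v$ has spin $\frac12$, and
$$\pi_1\pi_2\mu(\psi)=\sum_{\alpha,\gamma}\omega_\gamma^{(1)}\wedge\omega_\alpha^{(2)}\wedge I_\gamma I_\alpha v$$
violates (11). So the unique copy of $E_{21}\otimes H$ in $\Lambda^5T$ violates (11). This proves (10).

By (10), $b=\xi\lrcorner\Omega$ for a vector field $\xi$. Suppose $\xi\not\equiv0$. Parametrize the copy of $E\otimes H$ in $F$ by $z\mapsto\theta(z)$, where $\theta(z)$ has $b$-component $z\lrcorner\Omega$.

The module $S^2E\otimes S^2H$ occurs exactly once in $T\otimes F$. It is generated by $z\otimes\theta(z)$ with $0\ne z=eh\in T_1$. By the Ricci identity, $\nabla^2u\in T\otimes F$ has zero projection to $\mathfrak h^\perp\otimes\Lambda^4T$.

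The projection of $z\otimes\theta(z)$ is $A\mapsto\theta(z)_{Az}$, and $\mathfrak h^\perp z\supset T_1^\perp$. If it vanished, we would have $V\wedge(z\lrcorner\Omega)=0$ for every real unit $V\in T_1^\perp$. This is impossible for a nonzero 3-form, since $\dim T_1^\perp\ge4$. Hence $\nabla\xi$ has no component in $S^2E\otimes S^2H$.

Next, $\delta b=0$ gives $d\xi\lrcorner\Omega=0$, so $d\xi=0$. Thus $\nabla\xi\in\Lambda^2E\otimes\Lambda^2H$. It commutes with $I$, and so do its covariant derivatives. Therefore
$$\sum_iR(v_i,Iv_i)\xi=-2I\,\nabla^*\nabla\xi,$$
and (3) gives $\nabla^*\nabla\xi=\frac n{n+2}\lambda\xi$.

On the other hand, (6) and $\Delta\xi=\nabla^*\nabla\xi+\lambda\xi$ give $\nabla^*\nabla\xi=\lambda\xi$. This contradiction shows that $b=0$, and completes the proof of Theorem D. ∎
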